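\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\jD}{\langle D\rangle}
\newcommand{\Ec}{E_{crit}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Uniform scattering for 3D critical Klein--Gordon]{Global well-posedness and scattering, uniformly in the speed of light, for the energy-critical Klein--Gordon equation in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global spacetime bounds for the defocusing quintic Klein--Gordon equation in $\R^{1+3}$ which are uniform in the speed of light. The bounds depend only on the energy that is left once the rest energy of the charge has been subtracted. They hold for large complex data, with no symmetry and no finite mass assumption. This answers, for the modulated solutions that converge to the scalar Schr\"odinger equation, a question raised by Colliander, Keel, Staffilani, Takaoka and Tao. Induction on energy reduces matters to a relativistic core surrounded by a nonrelativistic cloud of possibly infinite mass. We exclude this object by an interaction Morawetz inequality for the Klein--Gordon equation, obtained by averaging the stress-energy tensor over large balls in spacetime.
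\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The nonrelativistic limit and main result}

We study the defocusing quintic Klein--Gordon equation
\begin{equation}\label{kg}
c^{-2}u_{tt}-\Delta u+c^2u+|u|^4u=0
\end{equation}
for a complex field $u$ on $\R^{1+3}$, where $c>0$ is the speed of light. It conserves the energy and the charge
\[
E_c=\int \frac{|u_t|^2}{2c^2}+\frac{|\nabla u|^2}2+\frac{c^2|u|^2}2+\frac{|u|^6}6\,dx,
\qquad Q_c=-\frac1{c^2}\int\Im(\bar uu_t)\,dx .
\]
The modulated field $v:=e^{ic^2t}u$ solves
\begin{equation}\label{mod}
c^{-2}v_{tt}-2iv_t-\Delta v+|v|^4v=0,
\end{equation}
which formally tends, as $c\to\infty$, to the energy-critical Schr\"odinger equation
\begin{equation}\label{nls}
2iU_t+\Delta U=|U|^4U .
\end{equation}
The Hamiltonian of \eqref{mod} is the \emph{modulated energy}
\[
H_c(v):=\int\frac{|v_t|^2}{2c^2}+\frac{|\nabla v|^2}2+\frac{|v|^6}6\,dx .
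\]
It equals $E_c-c^2Q_c$ when the mass $\int|v|^2$ is finite, but it makes sense on all of $\dot H^1\times L^2$. Along a nontrivial nonrelativistic limit $H_c$ stays bounded, while $E_c$ grows at least like $c^2$.

The large data theory is known at each fixed $c$ and in the limit. For the critical wave equation it is due to Grillakis \cite{Gr}, Shatah and Struwe \cite{SS}, Bahouri and Shatah \cite{BS}, and Bahouri and G\'erard \cite{BG}. For \eqref{kg}, Nakanishi \cite{N1} proved scattering, with bounds in terms of $E_c$. For \eqref{nls} the radial case is due to Bourgain \cite{Bo}, and the general case to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}.

The passage $c\to\infty$ was treated for subcritical powers in \cite{MNO,MN}, and at the level of scattering theory in \cite{N2}. For the cubic equation, bounds that are uniform over bounded sets of $H^2$ data were recently obtained in \cite{LLY}. At the critical power, uniform bounds were known for small energy. The large data problem is posed in \cite[\S16]{CKSTT}, where the lack of an interaction Morawetz inequality for \eqref{kg} is singled out as a major obstacle. Our main result solves it for \eqref{mod}.

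\begin{theorem}\label{main}
There is a nondecreasing function $M:[0,\infty)\to[0,\infty)$ with the following property. For every $c>0$ and all data in $\dot H^1\times L^2$, equation \eqref{mod} has a unique global solution with $(v,v_t)\in C^0_t(\dot H^1\times L^2)$ and $v\in L^5_{t,loc}L^{10}_x$, and
\begin{equation}\label{bound}
\|P_{\le c}v\|_{L^{10}_{t,x}}+\|\nabla P_{\le c}v\|_{L^5_tL^{30/11}_x}+c^{1/5}\|P_{>c}v\|_{L^5_tL^{10}_x}\le M(H_c(v)),
\end{equation}
the norms being taken on $\R\times\R^3$.
\end{theorem}

The splitting at frequency $c$ cannot be avoided. Above that frequency the flow scales like the wave equation, for which $\dot H^1$ does not control $L^{10}_{t,x}$.

\begin{corollary}\label{cor}
For each solution in Theorem \ref{main} there are solutions $v^\pm$ of the linear part of \eqref{mod}, with data in $\dot H^1\times L^2$, such that $\|v(t)-v^\pm(t)\|_{\dot H^1}\to0$ as $t\to\pm\infty$.

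Moreover, let $c_n\to\infty$, and let $v_n$ solve \eqref{mod} with $c=c_n$ and $H_{c_n}(v_n)$ bounded. Suppose $v_n(0)\rightharpoonup\phi$ in $\dot H^1$, and let $U$ solve \eqref{nls} with $U(0)=\phi$. Then $v_n\to U$ in $C^0_{t,loc}L^2_{x,loc}$. If $(v_n(0),c_n^{-1}\partial_tv_n(0))\to(\phi,0)$ strongly in $\dot H^1\times L^2$, then $P_{\le c_n}v_n\to U$ in $L^{10}_{t,x}(\R\times\R^3)$.
\end{corollary}

We should say what is not proved here. The theorems for \eqref{nls} and for the wave equation are used as inputs, so Theorem \ref{main} builds on \cite{CKSTT} and does not reprove it. The function $M$ is not explicit. Real-valued solutions of \eqref{kg} have $H_c=E_c$, and for them we obtain nothing uniform in $c$; see Section \ref{remarks}.

We now describe the proof. The substitution
\begin{equation}\label{scaling}
v(t,x)=c^{1/2}\tilde v(c^2t,cx)
\end{equation}
reduces \eqref{mod} to the case $c=1$ and preserves both sides of \eqref{bound}. We must therefore show that, for $c=1$, the spacetime norm is controlled by $H_1$ however large the mass may be. A solution can concentrate at frequencies much less than $1$, much greater than $1$, or comparable to $1$. The first two cases are governed by \eqref{nls} and by the wave equation. In the third, induction on energy produces a soliton-like solution. Its core is relativistic, so the Schr\"odinger identities do not apply to it. Its tail may behave like $|x|^{-1}$, so that $E_1$ is infinite and the classical Morawetz estimate is empty.

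We exclude this solution by pairing the momentum density with the energy density. For the Klein--Gordon equation the resulting identity contains the term $\partial_t^2|u|^2$, which has no sign. Our remedy is to average the whole stress-energy tensor over spacetime balls of a large radius $\ell$. The averaged tensor is still conserved. The terms without a sign become $O(\ell^{-3/2})$, while the nonlinear pressure contributes at least a multiple of $\ell^{-1}$. To control the errors we first show that every ball of radius $r\ge1$ carries mass $O(r)$.

Several of the ingredients are borrowed. The reduction to a compact solution follows \cite{Bo,BG,Ke,KM}. The use of the two limiting equations inside the Klein--Gordon equation follows \cite{IMN,KSV}, and approximating by a forced linear solution is also the method of \cite{LLY}. The additional decay in Section \ref{low} adapts \cite{KV1} and \cite{SZ}. The double Duhamel argument comes from \cite[\S14]{CKSTT} and \cite{KV2}. An interaction functional weighted by the energy density was used for the wave equation by Dodson \cite{Do}.

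Sections \ref{laws} and \ref{strich} collect the conservation laws and the local theory. Section \ref{overview} reduces Theorem \ref{main} to three propositions, which are proved in Sections \ref{limits}--\ref{mor}.

\subsection{Notation}

From now on $c=1$, $H:=H_1$, $F(z):=|z|^4z$ and $\cL:=\partial_t^2-2i\partial_t-\Delta$, so the equation is
\begin{equation}\label{eq}
\cL v+F(v)=0 .
\end{equation}
It is invariant under translations and under $v(t)\mapsto\bar v(-t)$. We write $\vec v=(v,v_t)$ and $\cH:=\dot H^1\times L^2$, where $\dot H^1\subset L^6$. The operators $P_{\le N}$, $P_N$, $P_{>N}$ are the usual smooth Littlewood--Paley projections, and $P:=P_{\le1}$. Sums over frequencies and radii are dyadic. We put $\jD:=(1-\Delta)^{1/2}$ and abbreviate $L^q_tL^r_x$ to $L^qL^r$. Repeated spatial indices are summed.

\section{Local conservation laws}\label{laws}

Let $v$ solve \eqref{eq} and put $u:=e^{-it}v$, a solution of \eqref{kg} with $c=1$. Define
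\begin{gather*}
\rho:=|u|^2,\qquad e:=\tfrac12\big(|u_t|^2+|\nabla u|^2+|u|^2\big)+\tfrac16|u|^6,\qquad p_j:=-\Re(\bar u_tu_j),\\
\Sigma_{jk}:=\Re(\bar u_ju_k),\qquad L:=|u_t|^2-e,\qquad T_{jk}:=\Sigma_{jk}+\delta_{jk}L .
\end{gather*}

\begin{lemma}\label{conserv}
If $\vec v\in C^0_t\cH$ and $v\in L^5_{loc}L^{10}$, then in the sense of distributions
\begin{equation}\label{div}
\partial_te+\partial_jp_j=0,\qquad \partial_tp_j+\partial_kT_{jk}=0,\qquad L=\tfrac13|v|^6+\tfrac14\Box\rho,
\end{equation}
where $\Box:=\partial_t^2-\Delta$.
\end{lemma}

\begin{proof}
For smooth solutions, multiply \eqref{kg} by $\bar u_t$, $\bar u_j$ and $\bar u$ and take real parts. In general, mollify in $x$ first. One can pass to the limit because $F(u)\in L^1_{loc}L^2$ and $\nabla_{t,x}u\in C^0_tL^2_{loc}$.
\end{proof}

The densities $e$ and $p$ need not be integrable, but
\[
h:=|v_t|^2+|\nabla v|^2+|v|^6
\]
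is. Since $|u_t|\le|v_t|+|v|$, and by Cauchy--Schwarz, we have for each $\nu\in\R^3$
\begin{equation}\label{pointwise}
e\lesssim\rho+h,\qquad|\nabla_{t,x}\rho|\le2(\rho h)^{1/2},\qquad(p\cdot\nu)^2\le|u_t|^2\,\Sigma_{jk}\nu_j\nu_k .
\end{equation}
The last inequality remains true when $p$, $|u_t|^2$ and $\Sigma$ are replaced by their averages against a nonnegative weight.

\section{Strichartz theory across the relativistic scale}\label{strich}

\subsection{Linear estimates}

Put $\omega_\pm:=\pm\jD-1$ and
\[
v_\pm:=\pm\frac{iv_t-\omega_\mp v}{2\jD},\qquad\text{so that}\quad v=v_++v_- .
\]
The equation $\cL v+G=0$ is equivalent to
\begin{equation}\label{half}
(i\partial_t-\omega_\pm)v_\pm=\pm\frac G{2\jD},
\end{equation}
and Plancherel's theorem gives
\begin{equation}\label{Hnorm}
\|\vec v\|_{\cH}\sim\|v_+\|_{\dot H^1}+\|v_-\|_{H^1}.
\end{equation}
For perturbation theory we use the weaker norm $\|\vec v\|_{\cX}:=\|v_+\|_{\dot H^1}+\|v_-\|_{\dot H^1}$.

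We recall the standard Klein--Gordon estimates (see \cite{MNO,IMN}, and \cite{KT}). The kernel of $e^{\pm it\jD}P_N$ is bounded by
\begin{equation}\label{disp}
C\min\big(N^3,\langle N\rangle^{5/2}|t|^{-3/2}\big),\qquad\text{and by } CN^2|t|^{-1}\text{ if }N\ge1 .
\end{equation}
Consequently, for $q>2$,
\begin{equation}\label{dyadic}
\|e^{\pm it\jD}P_Nf\|_{L^qL^r}\lesssim
\begin{cases}
\langle N\rangle^{5/(3q)}\|f\|_2&\text{if }\frac2q+\frac3r=\frac32,\\[2pt]
N\|f\|_2&\text{if }\frac1q+\frac3r=\frac12\text{ and }N\ge1 .
\end{cases}
\end{equation}
Define the spatial norms
\begin{gather*}
\|f\|_Y:=\|\nabla Pf\|_{30/11}+\|(1-P)f\|_{L^{30/11}\cap L^{10}},\qquad
\|f\|_W:=\|Pf\|_{30}+\|(1-P)f\|_{10},\\
\|f\|_Z:=\|\nabla\jD^{-1}f\|_2\le\min(\|f\|_2,\|\nabla f\|_2).
\end{gather*}
By Sobolev embedding, $Y=\dot W^{1,30/11}+(L^{30/11}\cap L^{10})$ and $\|f\|_W\lesssim\|f\|_Y$. In particular $C_c^\infty(\R^{1+3})$ is dense in the space $S:=L^5_tY$. We also set
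\[
\|v\|_{S^*}:=\|v\|_S+\|Pv\|_{L^{9/2}L^{54}}+\|(1-P)v\|_{L^4L^{12}} .
\]

\begin{lemma}\label{lin}
Let $\cL v+G=0$ on $I\times\R^3$, let $t_0\in I$, and put $A:=\|\vec v(t_0)\|_{\cX}+\|G\|_{L^1Z}$. Then
\begin{equation}\label{str}
\|v\|_{S^*}+\|\vec v\|_{L^\infty\cX}\lesssim A .
\end{equation}
If $0<K\le1$ and $|m(\xi)|\le|\xi|1_{|\xi|\ge K}$, then for every $r>0$
\begin{equation}\label{smoothing}
\|m(D)v\|_{L^2(I\times B(0,r))}\lesssim(r/K)^{1/2}A .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{half}, Duhamel's formula and Minkowski's inequality, it suffices to treat $v=e^{\pm it\jD}f$ with $A=\|\nabla f\|_2$. Then \eqref{str} follows from \eqref{dyadic}, Littlewood--Paley theory and Sobolev embedding. At low frequency one uses the pairs $(5,\frac{30}{11})$ and $(\frac92,\frac{54}{19})$, and at high frequency the pairs $(5,\frac{30}{11})$, $(5,10)$ and $(4,12)$.

For \eqref{smoothing} we may assume that $\pm\xi_j\ge|\xi|/2$ on the support of $\hat f$, for one $j$ and one sign. Then $|\partial_{\xi_j}\langle\xi\rangle|\gtrsim K$ on the relevant frequencies. Plancherel's theorem in $t$ and the other two spatial variables bounds the $L^2$ norm of $m(D)v$ on each hyperplane $x_j=\text{const}$ by $K^{-1/2}A$. Now integrate over $|x_j|\le r$.
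\end{proof}

\subsection{A quintilinear estimate}

\begin{lemma}\label{quint}
We have $\|f_1f_2f_3f_4f_5\|_Z\lesssim\sum_j\|f_j\|_Y\prod_{i\ne j}\|f_i\|_W$.
\end{lemma}

\begin{proof}
Split each factor into a low part $Pf_j$ and a high part $(1-P)f_j$. If all five are low, estimate the gradient of the product in $L^2$, using $\frac{11}{30}+\frac4{30}=\frac12$. If $k\ge1$ factors are high, estimate the product itself in $L^2$. Place the low factors in $L^{30}$, $k-1$ high factors in $L^{10}$, and the last in $L^{30/(13-2k)}$. This exponent lies between $\frac{30}{11}$ and $10$.
\end{proof}

In particular
\begin{equation}\label{lip}
\|F(v)-F(w)\|_{L^1Z}\lesssim(\|v\|_S+\|w\|_S)^4\|v-w\|_S .
\end{equation}

\subsection{Local theory and perturbations}

By \eqref{str}, \eqref{lip} and the contraction mapping principle, \eqref{eq} is locally well-posed in $\cX$, in the class of functions with finite $S$ norm on compact intervals. The time of existence is uniform on compact sets of data. A solution whose $S$ norm is finite up to a finite endpoint extends past it.

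Since $\|v\|_{10}\lesssim\|\nabla v\|_2+\|v\|_W$, such solutions have $F(v)\in L^1_{loc}L^2$. The energy inequality then shows that solutions with data in $\cH$ lie in $C^0_t\cH$, depend continuously on their data in that space on compact intervals, and conserve $H$. Conversely, by \eqref{str} every solution in the class of Theorem \ref{main} has locally finite $S$ norm, which gives the uniqueness statement. All solutions below have data in $\cH$.

\begin{lemma}[Perturbations]\label{perturb}
For each $B>0$ there are $\varepsilon_0,C>0$ such that the following holds. Let $\|w\|_{S(I)}\le B$ and $t_0\in I$, and suppose that
\[
\varepsilon:=\|\cL w+F(w)\|_{L^1_tZ(I)}+\|\vec v(t_0)-\vec w(t_0)\|_{\cX}\le\varepsilon_0 .
\]
Then the solution $v$ with data $\vec v(t_0)$ exists on $I$, and $\|v-w\|_{S(I)}+\|\vec v-\vec w\|_{L^\infty_t\cX(I)}\le C\varepsilon$.
\end{lemma}

\begin{proof}
Divide $I$ into $O_B(1)$ intervals on which $\|w\|_S$ is below a small absolute constant. On each one, \eqref{str}, \eqref{lip} and a continuity argument bound the difference by a constant times the sum of $\varepsilon$ and its initial $\cX$ norm. Iterate.
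\end{proof}

\begin{lemma}[Small potential energy]\label{small}
For each $E$ there are $\eta(E),C(E)>0$ such that every solution on $I$ with $H(v)\le E$ and $\sup_I\|v(t)\|_6\le\eta(E)$ obeys $\|v\|_{S(I)}\le C(E)$.
\end{lemma}

\begin{proof}
Let $X$ be the $S^*$ norm on a compact subinterval. H\"older's inequality gives $\|v\|_{L^5W}\lesssim\eta^{1/10}X^{9/10}+\eta^{1/5}X^{4/5}$. By Lemmas \ref{lin} and \ref{quint},
\[
X\lesssim E^{1/2}+X\big(\eta^{1/10}X^{9/10}+\eta^{1/5}X^{4/5}\big)^4 ,
\]
and a continuity argument finishes the proof.
\end{proof}

\section{Overview of the proof}\label{overview}

\subsection{Zeroth stage: Induction on energy}

Let $M_0(E)$ be the supremum of $\|v\|_{S(I)}$ over all compact intervals $I$ and all solutions on $I$ with $H(v)\le E$. The $L^{10}_{t,x}$ norm of $Pv$ is controlled by its $L^5L^{30}$ and $L^\infty L^6$ norms. So Theorem \ref{main} will follow once we show that $M_0$ is finite everywhere.

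Lemma \ref{perturb} with $w=0$ shows that $M_0(E)<\infty$ for small $E$. Suppose, for a contradiction, that
\[
\Ec:=\sup\{E:M_0(E)<\infty\}
\]
is finite. Then solutions with energy at most $E<\Ec$ are global and bounded in $S(\R)$ by $M_0(E)$.

\subsection{First stage: Localization at the relativistic scale}

\begin{proposition}[Compactness at times of large potential energy]\label{PS}
Let $v_n$ be maximal solutions with $\limsup H(v_n)\le\Ec$ and $\inf\|v_n(0)\|_6>0$. Suppose that their $S$ norms are infinite or tend to infinity. Then, after spatial translations, a subsequence of $\vec v_n(0)$ converges in $\cH$.
\end{proposition}

This is proved in Sections \ref{limits} and \ref{decouple}. No rescaling appears in the conclusion.

\begin{corollary}\label{ap}
There are a nonzero global solution $v$ and a piecewise constant function $x(t)$ such that $\{\vec v(t,\cdot+x(t)):t\in\R\}$ is precompact in $\cH$. Moreover, there are $C,\tau>0$ such that for all $s,t$
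\begin{equation}\label{track}
|x(t)-x(s)|\le C(1+|t-s|),\qquad\int_t^{t+\tau}\!\!\int_{|x-x(t)|\le C}|v|^2\,dx\,ds\ge C^{-1}.
\end{equation}
\end{corollary}

\begin{proof}
Let $\eta:=\eta(\Ec+1)$. Choose solutions with energies at most $\Ec+1/n$ whose $S$ norms tend to infinity. By Lemma \ref{small} and a time translation, we may assume that their $L^6$ norms at time $0$ are at least $\eta$. Proposition \ref{PS} and Lemma \ref{perturb} give a maximal solution $v$ with $H(v)\le\Ec$, $\|v(0)\|_6\ge\eta$ and infinite $S$ norm. Reversing time if necessary, the norm is infinite on the forward lifespan $[0,T_+)$.

Let $t_n\in[0,T_+)$, and let $s_n\le t_n$ be the last time at which $\|v(s_n)\|_6\ge\eta$. By Proposition \ref{PS}, translates of a subsequence of $\vec v(s_n)$ converge to the data of some solution $w$, with forward lifespan $[0,T')$. Suppose $\liminf(t_n-s_n)\ge T'$. Then $\|w(t)\|_6\le\eta$ on $(0,T')$, so $T'=\infty$ and $w\in S([0,\infty))$. By Lemma \ref{perturb}, $v$ has finite forward norm, which is false. Hence $\liminf(t_n-s_n)<T'$, and translates of a subsequence of $\vec v(t_n)$ converge by continuous dependence.

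The forward orbit therefore consists of translates of elements of a compact set $\mathcal K\subset\cH$, on which $H$ is a positive constant. Solutions with data in $\mathcal K$ exist for a uniform time $\tau$ in both directions, so $T_+=\infty$. Now replace $v$ by the solution whose data is a limit of translates of $\vec v(t_n)$ with $t_n\to\infty$. The set of translates of $\mathcal K$ is closed, since $0\notin\mathcal K$ and translates by diverging vectors tend weakly to zero. So the new solution stays in this set in both time directions, and is global.

The states reached from $\mathcal K$ in time at most $\tau$ also form a compact set that omits $0$. Hence $|x(t)-x(s)|\lesssim1$ for $|t-s|\le\tau$. This gives the first part of \eqref{track} and allows us to take $x(t)$ piecewise constant. If the second part failed for every $C$, compactness would give a solution with data in $\mathcal K$ that vanishes on $[0,\tau]$, which is impossible.
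\end{proof}

For the rest of this section $v$ is this solution, and constants may depend on it.

\subsection{Second stage: Control of the low frequencies}

\begin{proposition}[Local mass bound]\label{morrey}
There is $q<4$ such that
\begin{equation}\label{mass}
\sup_t\|v(t)\|_q\lesssim1,\qquad\sup_{t,y}\int_{B(y,r)}|v(t,x)|^2\,dx\lesssim r\quad\text{for all }r\ge1 .
\end{equation}
\end{proposition}

This is proved in Section \ref{low}. The energy alone gives only $O(r^2)$ in the second estimate.

\subsection{Third stage: An averaged interaction Morawetz estimate}

Fix a nonnegative $\theta\in C_c^\infty(\R^{1+3})$ of integral one, supported in the unit ball and positive on the closed ball of radius $\frac12$. For $\ell\ge1$, write
\[
[f]:=\ell^{-4}\theta(\cdot/\ell)*f
\]
for the average of $f$ in spacetime at scale $\ell$.

\begin{proposition}[Interaction Morawetz estimate]\label{morawetz}
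Let $v$ be any global solution obeying \eqref{mass}, and put $\delta:=\frac{12}q-3>0$. For $R\ge\ell\ge1$ and $T>0$,
\begin{multline}\label{im}
\int_0^T\!\!\iint_{|x-y|\le R}\frac{[|v|^6](t,x)\,[\rho](t,y)}{\ell+|x-y|}\,dx\,dy\,dt\\
\lesssim\int_0^T\mathcal Q_R(t)\,dt+(\ell^{-3/2}+R^{-\delta})T+C(\ell,R),
\end{multline}
where
\[
\mathcal Q_R(t):=\frac1R\iint_{|x-y|\le2R}[h](t,x)\,[\rho+h](t,y)\,dx\,dy .
\]
The implicit constant does not depend on $\ell$, $R$ or $T$.
\end{proposition}

This is proved in Section \ref{mor}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\ell$ be a large dyadic number and set
\[
m(t,r):=\int_{|y-x(t)|\le r}[\rho](t,y)\,dy .
\]
By \eqref{track} and H\"older's inequality there is a dyadic $C_0$, independent of $\ell$, such that for all $t$
\begin{equation}\label{core}
m(t,C_0\ell)\gtrsim1,\qquad\int_{|x-x(t)|\le C_0\ell}[|v|^6](t,x)\,dx\gtrsim1 .
\end{equation}
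Let $R\ge2C_0\ell$ be dyadic. Restricting $x$ to the ball in \eqref{core}, we see that the spatial integral on the left of \eqref{im} is
\[
\gtrsim\int_{|y-x(t)|\le R/2}\frac{[\rho](t,y)}{\ell+|y-x(t)|}\,dy\gtrsim\sum_{C_0\ell\le r\le R/2}\frac{m(t,r)}r .
\]
In $\mathcal Q_R$, separate the regions $|x-x(t)|\le2R$ and $|x-x(t)|>2R$, using \eqref{mass} in the second. This gives
\[
\mathcal Q_R(t)\lesssim\frac{m(t,4R)}R+\frac1R+\int_{|x-x(t)|>2R}[h](t,x)\,dx .
\]
For fixed $\ell$ the last term tends to zero as $R\to\infty$, uniformly in $t$, by compactness and \eqref{track}.

By \eqref{mass} and a diagonal argument, there are $T_n\to\infty$ such that
\[
\mu(r):=\lim_n\frac1{T_n}\int_0^{T_n}\frac{m(t,r)}r\,dt
\]
exists for every dyadic $r\ge1$, and $\mu(r)\lesssim1$. Dividing \eqref{im} by $T=T_n$, we obtain
\[
\sum_{C_0\ell\le r\le R/2}\mu(r)\lesssim\mu(4R)+\ell^{-3/2}+o_{R\to\infty}(1).
\]
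The right side is bounded, so the series converges and $\mu(R)\to0$. Letting $R\to\infty$ now gives $\mu(C_0\ell)\lesssim\ell^{-3/2}$. But \eqref{core} gives $\mu(C_0\ell)\gtrsim\ell^{-1}$. For large $\ell$ this is a contradiction.
\end{proof}

\section{One bubble at an extreme frequency $\implies$ spacetime bounded}\label{limits}

A \emph{frame} is a sequence $(N_n,\tau_n)$ of one of the following three kinds. Each comes with a limiting operator and two limiting spaces.
\[
\begin{array}{l|c|c|c|c|c}
&N_n&\tau_n&\cL_\infty&Y_\infty&Z_\infty\\\hline
\text{Schr\"odinger}&\to0&N_n^2&-2i\partial_t-\Delta&\dot W^{1,30/11}&\dot H^1\\
\text{wave}&\to\infty&N_n&\partial_t^2-\Delta&L^{10}&L^2\\
\text{unit}&1&1&\cL&Y&Z
\end{array}
\]
Put $g_nf(t,x):=N_n^{1/2}f(\tau_nt,N_nx)$. Then
\begin{equation}\label{gscale}
F(g_nf)=N_n^2g_nF(f),\qquad\|N_n^2g_nG\|_{L^1Z}\le\|G\|_{L^1Z_\infty}.
\end{equation}
The estimates \eqref{str} and \eqref{lip} have standard analogues for $\cL_\infty$ in the spaces $L^5Y_\infty$ and $L^1Z_\infty$.

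A \emph{profile} is a pair $\vec\phi=(\phi_0,\phi_1)\in\cH$, where we require $\phi_1=0$ in a Schr\"odinger frame. We write
\[
\vec\phi_n:=\big(N_n^{1/2}\phi_0(N_nx),\,N_n^{3/2}\phi_1(N_nx)\big),
\]
so that $H(\vec\phi_n)=H(\vec\phi)$. As data for $\cL_\infty$ in a Schr\"odinger frame, $\vec\phi$ means just $\phi_0$.

We use the following two known theorems.

\begin{theorem}\label{known}
In a Schr\"odinger frame \cite{CKSTT}, and in a wave frame \cite{SS,BS,BG,N1}, the equation $\cL_\infty U+F(U)=0$ has, for every profile $\vec\phi$, a global finite energy solution $U\in L^5_t(\R;Y_\infty)$ with data $\vec\phi$.
\end{theorem}

The wave equation result is often stated for real solutions; its proof is the same for complex ones.

\begin{proposition}\label{bubble}
In a Schr\"odinger or wave frame, let $U$ be as in Theorem \ref{known}. For large $n$ the solutions $V_n$ of \eqref{eq} with data $\vec\phi_n$ are global and bounded in $S(\R)$. For every $\psi\in C_c^\infty(\R^{1+3})$,
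\begin{equation}\label{approx}
\limsup_n\|V_n-g_n\psi\|_S\lesssim\|U-\psi\|_{L^5Y_\infty}.
\end{equation}
\end{proposition}

\begin{proof}
We first prove a linear statement. Let $G\in L^1Z_\infty$. Suppose that $\cL a_n+N_n^2g_nG=0$ with data $\vec\phi_n$, and that $\cL_\infty A+G=0$ with data $\vec\phi$. We claim that
\begin{equation}\label{linapprox}
\limsup_n\|a_n-g_n\psi\|_S\lesssim\|A-\psi\|_{L^5Y_\infty}.
\end{equation}
By \eqref{str} and \eqref{gscale}, both sides are Lipschitz in $(\vec\phi,G)$, uniformly in $n$. So we may assume that $\phi_0$, $\phi_1$ and $G$ are Schwartz functions with spatial frequencies in a fixed annulus, and that $G$ has compact support in time. Write $a_{n,\pm}=g_nA_{n,\pm}$ and $A_n:=A_{n,+}+A_{n,-}$. By \eqref{half},
\[
\big(i\partial_t-\tau_n^{-1}\omega_\pm(N_nD)\big)A_{n,\pm}=\pm\frac{N_n^2}{2\tau_n\langle N_nD\rangle}G .
\]

In a Schr\"odinger frame, $\tau_n^{-1}\omega_+(N_n\xi)\to|\xi|^2/2$ smoothly on the annulus, and $A_{n,+}(0)\to\phi_0$. Hence $A_{n,+}(t)\to A(t)$ in the Schwartz topology for each $t$. By \eqref{disp} we have $\|A_{n,+}(t)\|_{Y_\infty}\lesssim\langle t\rangle^{-2/5}$ uniformly in $n$, so the convergence holds in $L^5Y_\infty$. The other component has data of size $O(N_n^2)$ and oscillates at frequency comparable to $N_n^{-2}$. One integration by parts in its Duhamel integral, followed by \eqref{dyadic}, shows that it is $O(N_n^2)$ in $L^5Y_\infty$. Finally $\|f\|_Y\lesssim\|\nabla f\|_{30/11}$, so $\|g_n(A_n-\psi)\|_S\lesssim\|A_n-\psi\|_{L^5Y_\infty}$. This proves \eqref{linapprox}.

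In a wave frame, $\tau_n^{-1}\omega_\pm(N_n\xi)\to\pm|\xi|$ on the annulus, and \eqref{disp} gives $\|A_n(t)\|_{10}\lesssim\langle t\rangle^{-4/5}$. Thus $A_n\to A$ in $L^5L^{10}$, and $g_n$ preserves this norm. The other two parts of the $S$ norm of $a_n-g_n\psi$ are controlled by
\[
\|a_n\|_{L^5L^{30/11}}+\|g_n\psi\|_{L^5L^{30/11}}\lesssim N_n^{-2/3}+N_n^{-4/5},
\]
where we used \eqref{dyadic}. This again proves \eqref{linapprox}.

Now take $G=F(U)$, so that $A=U$. The functions $a_n$ are bounded in $S$. By \eqref{gscale},
\[
\|\cL a_n+F(a_n)\|_{L^1Z}\le\|F(a_n)-F(g_n\psi)\|_{L^1Z}+\|F(\psi)-F(U)\|_{L^1Z_\infty}.
\]
Let $n\to\infty$ and then $\psi\to U$ in $L^5Y_\infty$. By \eqref{lip} and \eqref{linapprox}, the left side tends to zero. Lemma \ref{perturb} gives $\|V_n-a_n\|_S\to0$, and the proposition follows.
\end{proof}

\section{A bubble and a remainder $\implies$ spacetime bounded}\label{decouple}

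We next show that a solution which is weakly trivial in a frame does not interact with a bubble in that frame.

\begin{lemma}[Weak limits]\label{weak}
Fix a frame. Let $w_n$ be global solutions which are bounded in energy and in $S(\R)$, and put $\tilde w_n:=g_n^{-1}w_n$. Suppose that $\tilde w_n(0)\rightharpoonup\phi_0$ in $\dot H^1$ and, unless the frame is Schr\"odinger, that $\partial_t\tilde w_n(0)\rightharpoonup\phi_1$ in $L^2$. Then $\tilde w_n\to U$ in $C^0_{t,loc}L^2_{x,loc}$, where $U\in L^5Y_\infty$ is the solution of $\cL_\infty U+F(U)=0$ with these data.
\end{lemma}

\begin{proof}
The sequence $\tilde w_n$ is bounded in $L^\infty\dot H^1$. In a wave or unit frame, $\partial_t\tilde w_n$ is bounded in $L^\infty L^2$, and $\partial_t^2\tilde w_n$ is bounded in $L^\infty(\dot H^{-1}+L^2)$ by the equation. In a Schr\"odinger frame, \eqref{Hnorm} shows that $g_n^{-1}w_{n,-}$ is $O(N_n)$ in $L^\infty L^2$, and \eqref{half} shows that $\partial_tg_n^{-1}w_{n,+}$ is bounded in $L^\infty\dot H^{-1}$.

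In all cases the Rellich and Arzel\`a--Ascoli theorems give subsequential limits $U$ in $C^0_{t,loc}L^2_{x,loc}$, with the stated data. The convergence also holds in $L^5_{loc}(\R^{1+3})$, so $U$ solves the limiting equation in distributions.

In a Schr\"odinger frame $g_n^{-1}(1-P)w_n\to0$ in $L^\infty L^2$, and in a wave frame $g_n^{-1}Pw_n\to0$ uniformly. Hence the $S$ bound implies $U\in L^5Y_\infty$ by weak lower semicontinuity. Then $F(U)\in L^1Z_\infty$, so $U$ obeys Duhamel's formula. It is unique by the analogue of \eqref{lip}, and therefore the whole sequence converges.
\end{proof}

\begin{lemma}[Decoupling]\label{dec}
Let $w_n$ be as in Lemma \ref{weak}, with zero limiting data, and let $\psi\in C_c^\infty(\R^{1+3})$. Then
\[
\|F(g_n\psi+w_n)-F(g_n\psi)-F(w_n)\|_{L^1Z}\to0 .
\]
\end{lemma}

\begin{proof}
Let $B$ be a compact cylinder containing the support of $\psi$. By Lemma \ref{weak}, $\tilde w_n\to0$ in $L^\infty L^2(B)$. Up to conjugations, we must estimate products of five factors, among which both $g_n\psi$ and $w_n$ occur.

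In a wave or unit frame we use the $L^1L^2$ norm, which is unchanged when we undo the rescaling. Since $\tilde w_n$ is bounded in $L^5L^{10}(B)$, it tends to zero in $L^4L^8(B)$. There are at most four factors $\tilde w_n$, and $\psi$ is bounded, so the claim follows.

Now consider a Schr\"odinger frame. Split each $w_n$ into $Pw_n$ and $(1-P)w_n$, and let $k\le4$ be the number of high factors. The factors $Pw_n$ and $g_n\psi$ are bounded in $L^5L^{30}$. If $k\ge2$, we estimate in $L^1L^2$. Place one factor $g_n\psi$ in $L^5L^\infty$, where its norm is $O(N_n^{1/10})$. Place the high factors in $L^5L^{30k/(11+k)}$ and the rest in $L^5L^{30}$. The product tends to zero.

For $k\le1$, define $\Gamma_n$ by
\[
|\nabla Pw_n|+|(1-P)w_n|=N_n^{3/2}\Gamma_n(N_n^2t,N_nx).
\]
We claim that $\Gamma_n\to0$ in $L^2(B)$. For fixed $A\ge1$, the frequencies of $w_n$ above $AN_n$ contribute $O(A^{-1/2})$, by \eqref{smoothing} with $K=AN_n$ and $r\sim N_n^{-1}$. The remaining part is $|\nabla P_{\le A}\tilde w_n|$ for large $n$. It tends to zero pointwise and boundedly, because $\tilde w_n(t)\rightharpoonup0$ in $\dot H^1$. This proves the claim. As $\Gamma_n$ is bounded in $L^5L^{30/11}$, we also have $\Gamma_n\to0$ in $L^{5/2}(B)$.

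If $k=1$ we estimate the product in $L^1L^2$, and if $k=0$ we estimate its gradient there. After undoing the rescaling, there are two kinds of terms. The first kind contains a factor bounded by $\Gamma_n$. We place that factor in $L^{5/2}(B)$, one factor $\psi$ in $L^\infty$, and the other three in $L^5L^{30}$. The second kind has $k=0$ and the derivative on $\psi$. Here we use that $g_n^{-1}Pw_n$ is bounded in $L^5L^{30}$ and tends to zero in $L^\infty L^2(B)$, hence in $L^4L^8(B)$. Both kinds tend to zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PS}]
The refined Sobolev inequality \cite{GMO}
\[
\|f\|_6\lesssim\|\nabla f\|_2^{1/3}\big(\sup_NN^{-1/2}\|P_Nf\|_\infty\big)^{2/3}
\]
gives dyadic $N_n$ such that, after a translation, $|P_{N_n}v_n(0,0)|\gtrsim N_n^{1/2}$. Along a subsequence $N_n$ tends to $0$, tends to $\infty$, or is constant. We use the Schr\"odinger, wave or unit frame accordingly.

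Passing to a further subsequence, $g_n^{-1}v_n(0)$ converges weakly and almost everywhere to some $\phi_0\ne0$. In a wave or unit frame let $\phi_1$ be a weak limit of $\partial_tg_n^{-1}v_n(0)$; in a Schr\"odinger frame put $\phi_1=0$. Let $\vec r_n:=\vec v_n(0)-\vec\phi_n$. By weak convergence and the Brezis--Lieb lemma \cite{BL},
\[
H(v_n)=H(\vec\phi)+H(\vec r_n)+o(1).
\]
If the frame is the unit frame and $H(\vec\phi)\ge\Ec$, then $\vec r_n\to0$ in $\cH$ and we are done. We show that every other case is impossible.

Since $H(\vec\phi)>0$, we have $\limsup H(\vec r_n)<\Ec$. So for large $n$ the solutions $w_n$ with data $\vec r_n$ are global and bounded in $S$, and Lemma \ref{dec} applies to them. The solutions $V_n$ with data $\vec\phi_n$ are also global and bounded in $S$, and $\limsup\|V_n-g_n\psi\|_S$ can be made arbitrarily small by the choice of $\psi$. This follows from Proposition \ref{bubble} in a Schr\"odinger or wave frame. In the unit frame it follows from $H(\vec\phi)<\Ec$ and density.

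By \eqref{lip} and Lemma \ref{dec},
\[
\|F(V_n+w_n)-F(V_n)-F(w_n)\|_{L^1Z}\to0 .
\]
The function $V_n+w_n$ has the same data as $v_n$. Lemma \ref{perturb} therefore bounds $\|v_n\|_{S(\R)}$ for large $n$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}, given Theorem \ref{main}]
Since $F(v)\in L^1Z$, the functions $e^{it\omega_\pm}v_\pm(t)$ converge in $\dot H^1$ in both time directions. By \eqref{Hnorm} and conservation of $H$, the limits define data in $\cH$. This gives scattering.

Under \eqref{scaling}, the limit $c_n\to\infty$ becomes the Schr\"odinger frame $N_n=1/c_n$. The local convergence is then Lemma \ref{weak}, whose hypothesis is supplied by the finiteness of $M_0$. For strongly convergent data, Proposition \ref{bubble} and Lemma \ref{perturb} give $P_{\le c_n}v_n\to U$ in $L^5\dot W^{1,30/11}\subset L^5L^{30}$. Interpolation with $L^\infty L^6$ gives convergence in $L^{10}_{t,x}$.
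\end{proof}

\section{The mass on balls: a double Duhamel argument}\label{low}

We prove Proposition \ref{morrey}. By \eqref{Hnorm}, $v-Pv_+$ is bounded in $L^2\cap L^6$, so only $Pv_+$ is at issue. Write $\omega:=\omega_+$.

The functions $v_+(T,\cdot+x(T))$ lie in a compact subset of $\dot H^1$. Approximating them by finitely many test functions and using \eqref{disp}, we find that $e^{iT\omega}v_+(T)\rightharpoonup0$ in $\dot H^1$ as $|T|\to\infty$. Hence, for either sign and weakly in $\dot H^1$,
\begin{equation}\label{nowaste}
v_+(t)=\lim_{T\to\pm\infty}i\int_t^Te^{-i(t-s)\omega}\frac{F(v(s))}{2\jD}\,ds .
\end{equation}
For $N\le1$, interpolating \eqref{disp} with Plancherel's theorem shows that the kernel of $e^{-it\omega}\jD^{-1}$ at frequency $N$ has $L^r$ norm $O(N^{3-3/r}\langle N^2t\rangle^{-3/2+3/r})$. This is integrable in $t$ when $r>6$. Thus
\begin{equation}\label{vN}
\|P_Nv_+\|_{L^\infty L^r}\lesssim N^{1-3/r}\|P_NF(v)\|_{L^\infty L^1}\qquad(N\le1,\ 6<r\le\infty).
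\end{equation}

\subsection{Additional decay}

Put $b_N:=N^{-1/2}\|P_Nv\|_{L^\infty_{t,x}}$, which is bounded by Bernstein's inequality. Let $\eta>0$ be small. By compactness there is $N_0$ such that $w:=P_{\le N_0}v$ obeys $\|\nabla w\|_{L^\infty L^2}\le\eta$. Then
\[
\|F(v)-F(w)\|_1\lesssim\|v-w\|_3\|v\|_6^4\le C_\eta .
\]
Write $w_{\le M}:=P_{\le M}w$. We have
\[
\|w_{\le M}\|_8^4\le\|w_{\le M}\|_6^3\|w_{\le M}\|_\infty\lesssim\eta^3\beta_M,\qquad\beta_M:=\sum_{M'\le M}(M')^{1/2}b_{M'} .
\]
It follows that
\begin{gather*}
\|P_NF(w_{\le N})\|_1\lesssim N^{-1}\|\nabla F(w_{\le N})\|_1\lesssim\eta^4N^{-1}\beta_N,\\
\|F(w_{\le M})-F(w_{\le M/2})\|_1\lesssim\|P_Mw\|_2\,\eta^3\beta_M\lesssim\eta^4M^{-1}\beta_M .
\end{gather*}
Sum the second estimate over $M>N$. Insert the result in \eqref{vN} with $r=\infty$, and use $\|P_Nv_-\|_\infty\lesssim N^{3/2}$. We obtain, for all $N$,
\[
b_N\le C_\eta\min(N^{1/2},1)+C\eta^4\sum_M\min\Big(\frac MN,\frac NM\Big)^{1/2}b_M,
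\]
with $C$ independent of $\eta$. For small $\eta$, the operator in the last term has norm at most $\frac12$ both on $\ell^\infty$ and on the space of sequences that are $O(N^{2/5})$. Iterating the inequality gives $b_N\lesssim N^{2/5}$.

So $\|P_Nv\|_\infty\lesssim N^{9/10}$. Interpolating with $\|P_Nv\|_2\lesssim N^{-1}$ gives $\|P_Nv\|_5\lesssim N^{7/50}$, which is summable over $N\le1$. Therefore
\begin{equation}\label{L1}
\sup_t\|F(v(t))\|_1=\sup_t\|v(t)\|_5^5<\infty .
\end{equation}
Now \eqref{vN} gives $\|P_Nv_+\|_{12}\lesssim N^{3/4}$. Interpolating once more with $\|P_Nv_+\|_2\lesssim N^{-1}$, we get a positive power of $N$ in $L^q$ whenever $q>42/11$. This proves the first part of \eqref{mass}.

\subsection{Pairing the past with the future}

Fix $t$, and take $y=0$ by translation. Let $\chi\ge0$ be a Schwartz function with $\chi\ge1$ on the unit ball and $\hat\chi$ supported in the unit ball. Put $\chi_r:=\chi(\cdot/r)$ and $\kappa(D):=P/(2\jD)$.

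In $\langle\chi_rPv_+(t),Pv_+(t)\rangle$, use \eqref{nowaste} with $T\to-\infty$ in the first factor and with $T\to+\infty$ in the second. With \eqref{L1} this gives
\[
\int\chi_r|Pv_+(t)|^2\,dx\lesssim\int_0^\infty\!\!\int_0^\infty\big\|\kappa(D)e^{-i\sigma\omega}\chi_re^{-is\omega}\kappa(D)\big\|_{L^1\to L^\infty}\,d\sigma\,ds .
\]
Applying the dispersive estimate to each propagator bounds the integrand by $Cr^3(\sigma s)^{-3/2}$.

For a second bound, note that the kernel of this operator at $(x,x')$ is a constant times
\[
\int\widehat{\chi_r}(\zeta)e^{i\zeta\cdot x}\int e^{i(x-x')\cdot\xi-i\sigma\omega(\xi+\zeta)-is\omega(\xi)}\kappa(\xi+\zeta)\kappa(\xi)\,d\xi\,d\zeta .
\]
Here $|\zeta|\le1$ and $\|\widehat{\chi_r}\|_1\lesssim1$. Because $\sigma$ and $s$ are both positive, the functions $(\sigma\omega(\xi+\zeta)+s\omega(\xi))/(\sigma+s)$ are uniformly smooth and uniformly strictly convex for $|\xi|\le2$. Stationary phase \cite{St} bounds the kernel by $C(\sigma+s)^{-3/2}$.

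By symmetry we may take $\sigma\ge s$. We conclude that
\[
\int\chi_r|Pv_+(t)|^2\,dx\lesssim\int_0^\infty\!\!\int_s^\infty\sigma^{-3/2}\min(1,r^3s^{-3/2})\,d\sigma\,ds\lesssim r .
\]
This completes the proof of Proposition \ref{morrey}.\qed

\section{Interaction Morawetz for the averaged tensor}\label{mor}

We prove Proposition \ref{morawetz}.

\subsection{Bounds on the averaged densities}

Averaging preserves \eqref{div}, and it preserves bounds that are uniform under translations. So for $r\ge1$ and all $t,y$, with constants independent of $\ell$,
\begin{equation}\label{avg}
\int[h]\,dx\lesssim1,\qquad\int_{B(y,r)}[\rho]\,dx\lesssim r,\qquad\int_{B(y,r)}|\Box[\rho]|\,dx\lesssim\ell^{-1}r^{1/2}.
\end{equation}
For the last estimate, put one derivative on the averaging kernel and one on $\rho$, and use \eqref{pointwise}, Cauchy--Schwarz and \eqref{mass}.

Putting both derivatives on the kernel gives $\|\Box[\rho]\|_{q/2}\lesssim\ell^{-2}$. Since $3(2-\frac4q)=3-\delta$, Young's inequality yields
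\begin{equation}\label{young}
\iint_{|x-y|\le r}[\rho](x)\big([\rho]+\ell^2|\Box[\rho]|\big)(y)\,dx\,dy\lesssim r^{3-\delta}.
\end{equation}

We have $\rho\in L^\infty L^2$. So all the averaged densities, and all their derivatives, are bounded in $L^1+L^2$ uniformly in time. Any pairing of two of them against a test function of $x-y$ is therefore bounded in time. This also justifies the differentiations and integrations by parts below.

\subsection{The identity}

Let $\varphi$ be a radial test function which equals $1$ on $B(0,1)$ and is supported in $B(0,2)$. Put
\[
a(z):=\varphi(z/R)\,\alpha(z),\qquad\alpha(z):=(\ell^2+|z|^2)^{1/2}.
\]
Then $|\nabla^ka|\lesssim(\ell+|z|)^{1-k}$. For $|z|\le R$ the Hessian of $a$ has eigenvalues $\alpha^{-1},\alpha^{-1},\ell^2\alpha^{-3}$. Hence, in that region,
\begin{equation}\label{weight}
0\le(a_{jk})\le\tfrac12\Delta a\,(\delta_{jk}),\qquad\Delta a\ge2\alpha^{-1},\qquad-\Delta^2a=15\ell^4\alpha^{-7}\ge0 .
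\end{equation}
Below, $a$ and its derivatives are evaluated at $x-y$. Define
\[
\mathcal M(t):=\iint a_j\,[p_j](x)\,[e](y)\,dx\,dy .
\]
By \eqref{div},
\[
\mathcal M'=\iint a_{jk}\big([T_{jk}](x)[e](y)-[p_j](x)[p_k](y)\big)\,dx\,dy .
\]
In the term containing $\Sigma_{jk}$, write $e=|u_t|^2-L$, and exchange $x$ and $y$ in the part involving $L$. Then substitute $L=\frac13|v|^6+\frac14\Box\rho$. The result is $\mathcal M'=I_1+I_2+I_3+I_4+I_5$, where
\begin{align*}
I_1&:=\iint a_{jk}\big([\Sigma_{jk}](x)[|u_t|^2](y)-[p_j](x)[p_k](y)\big),\\
I_2&:=\frac13\iint[|v|^6](x)\big(\Delta a\,[e](y)-a_{jk}[\Sigma_{jk}](y)\big),\\
I_3&:=-\frac14\iint\Delta^2a\,[\rho](x)[e](y),\\
I_4&:=-\frac14\iint a_{jk}\,\Box[\rho](x)[\Sigma_{jk}](y),\\
I_5&:=\frac14\iint\Delta a\,\partial_t^2[\rho](x)[e](y).
\end{align*}

\subsection{The terms with a sign}

Consider first the region $|x-y|\le R$. By the averaged form of \eqref{pointwise}, for every vector $\nu$,
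\[
2\,([p](x)\cdot\nu)([p](y)\cdot\nu)\le\nu_j\nu_k\big([\Sigma_{jk}](x)[|u_t|^2](y)+[\Sigma_{jk}](y)[|u_t|^2](x)\big).
\]
Diagonalizing $(a_{jk})$ and symmetrizing in $x,y$, we see that this region contributes a nonnegative amount to $I_1$. By \eqref{weight} it also contributes a nonnegative amount to $I_3$. For $I_2$, \eqref{weight} gives
\[
\Delta a\,[e]-a_{jk}[\Sigma_{jk}]\ge\Delta a\,\big[e-\tfrac12|\nabla u|^2\big]\ge\tfrac12\Delta a\,[\rho]\ge\frac{[\rho]}{\ell+|x-y|}.
\]

In the region $R\le|x-y|\le2R$ we have $|\nabla^2a|\lesssim R^{-1}$. By \eqref{pointwise} its contribution to $I_1+I_2$ is $O(\mathcal Q_R)$. By \eqref{avg} and \eqref{young}, its contribution to $I_3$ is $O(R^{-2}+R^{-\delta})$. We may assume $q>3$, so that $\delta<1$. Thus
\begin{equation}\label{good}
I_1+I_2+I_3\ge\frac13\iint_{|x-y|\le R}\frac{[|v|^6](x)[\rho](y)}{\ell+|x-y|}-C\mathcal Q_R-CR^{-\delta}.
\end{equation}

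\subsection{The terms without a sign}

Decomposing dyadically in $|x-y|$ and using \eqref{avg}, we get
\[
|I_4|\lesssim\Big(\int[h]\,dy\Big)\sum_{r\gtrsim\ell}r^{-1}\cdot\ell^{-1}r^{1/2}\lesssim\ell^{-3/2}.
\]

For $I_5$ we move the time derivatives onto $[e]$. Put
\[
\mathcal N(t):=\frac14\iint\Delta a\,\big(\partial_t[\rho](x)\,[e](y)-[\rho](x)\,\partial_t[e](y)\big).
\]
Since $\partial_t^2e=\partial_j\partial_kT_{jk}$ by \eqref{div},
\[
I_5=\mathcal N'+\frac14\iint\Delta a_{jk}\,[\rho](x)[T_{jk}](y).
\]
Now $|[T_{jk}]|\lesssim[h]+|\Box[\rho]|$. Hence \eqref{avg} and \eqref{young} give
\[
|I_5-\mathcal N'|\lesssim\sum_{r\gtrsim\ell}r^{-3}\big(r+\ell^{-2}r^{3-\delta}\big)\lesssim\ell^{-2}.
\]

Combine these two estimates with \eqref{good} and integrate over $[0,T]$. Since $|\mathcal M|+|\mathcal N|\le C(\ell,R)$ at all times, we obtain \eqref{im}. This proves Proposition \ref{morawetz}, and with it Theorem \ref{main}.\qed

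\section{Remarks}\label{remarks}

For solutions of \eqref{kg} of finite mass, we may apply Theorem \ref{main} to either $u$ or $\bar u$. The scattering norm is therefore bounded by a function of $E_c-c^2|Q_c|$. Even for $c=1$ this strengthens the bound of \cite{N1}, which depends on the full energy.

The theorem is not uniform for data that contain comparable amounts of positive and negative charge, such as real data. The quantity $H_c$ is then of size $c^2$. No conservation law bounds the $\dot H^1$ norm uniformly in that case, because the nonlinearity can convert rest energy into kinetic energy at frequencies near $c$. We do not know whether uniform bounds hold for such data.

The defocusing sign enters the rigidity argument through the term $I_2$. The focusing Schr\"odinger equation below the ground state is treated in \cite{SZ}. It is natural to expect a version of Theorem \ref{main} under the same threshold, but this would require a coercivity estimate for $I_1+I_2$, which we have not proved.

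\end{document}
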